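\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fz}{\mathfrak z}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ind}{{\rm Ind}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\gr}{{\rm gr}}

\begin{document}

\title[Lifts to the Witt vectors]{Local Galois representations and their lifts to the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

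\begin{abstract}
We show that every representation of the absolute Galois group of a $p$-adic field $K$ over a finite field $k$ of characteristic $p$ lifts to the ring of Witt vectors $W(k)$. The same holds for closed orientable surface groups. The obstructions are torsion elements in modules of coinvariants, and we make these modules torsion-free by lifting along the socle filtration. By deforming the resulting lifts we obtain crystalline ones over any coefficient ring which contains the integers of $K$. In particular, the regular crystalline lifts of Emerton and Gee exist over an unramified extension of the Galois closure of $K$.

\vspace{0.2cm}
\noindent MSC Class: 11F80, 11S25, 20J06, 57K20.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with lifting representations from characteristic $p$ to characteristic zero, when the ring of coefficients is prescribed in advance. Throughout, $K$ and $E$ are finite extensions of $\Q_p$ and $G_K$ is the absolute Galois group of $K$. We write $\cO$ for the ring of integers of $E$, $\varpi$ for a uniformizer and $k$ for the residue field. The main case is the smallest possible one, where $\cO$ is the ring $W(k)$ of Witt vectors. Representations of $G_K$ are always continuous.

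\begin{definition}
A {\em lift to $\cO$} of a homomorphism $\bar\rho:\Gamma\to \GL_n(k)$ is a homomorphism $\rho:\Gamma\to \GL_n(\cO)$ whose reduction mod $\varpi$ is $\bar\rho$.
\end{definition}

Khare (\cite{Khare}) showed that two-dimensional representations of the absolute Galois group of any field lift to $W(k)/p^2$. Merkurjev and Scavia (\cite{MS}) proved that this fails in higher dimension. For local fields, B\"ockle (\cite{Bockle}) obtained lifts to $W(k)/p^2$ in all dimensions. The existence of lifts to characteristic zero resisted much longer (see \cite{GHLS}). It was established by Emerton and Gee (\cite{EG}) by means of their moduli stacks of $(\varphi,\Gamma)$-modules, and it also follows from the flatness of deformation rings proved by B\"ockle, Iyengar and Pa\v{s}k\={u}nas (\cite{BIP}).

Both arguments rest on dimension estimates, and they produce a lift over some finite extension of $\cO$, which may be ramified. As far as we know, the existence of lifts to $W(k)$, and even to $W(k)/p^3$, has remained open in general. Our first result settles this problem:

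\begin{theorem}\label{witt}
Every representation $\bar\rho:G_K\to \GL_n(k)$ has a lift to $W(k)$. One can choose the lift to be semistable over a tamely ramified extension of $K$, with Hodge--Tate weights in $\{0,1,\ldots,\ell-1\}$, where $\ell$ is the length of the socle filtration of $\bar\rho$.
\end{theorem}

Here and below the cyclotomic character $\chi$ has Hodge--Tate weight $1$.

The proof has a parallel in the work of Funar and Pagotto (\cite{FP}), who lift homomorphisms from surface groups of large genus along the projection of the braid group onto the symmetric group. Their obstruction is a map from the torsion group $H_2(G)$, with $G$ finite, to the $G$-coinvariants of the abelianized pure braid group. It vanishes because these coinvariants are torsion-free (\cite[Lemma 3.2]{FP}), and genus stabilization then turns this into an actual lift.

In our setting duality identifies the obstruction group itself with a module of coinvariants, so that no stabilization is needed. These coinvariants usually have torsion. However, they depend on the part of the lift which is already constructed, and we can keep them torsion-free at every step. To do so we lift one whole layer of the socle filtration at a time, with one more Tate twist for each layer.

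The closest earlier argument is due to Conti, Demarche and Florence (\cite{CDF}), who lift triangular representations of local Galois groups and surface groups step by step, by means of what they call Kummer flags. They deduce the existence of lifts mod $p^2$ for all mod $p$ representations of surface groups, and of $G_K$ when $\mu_{p^2}\subset K$. The use of cyclotomic twists along a flag appears in their work, and it goes back to De Clercq and Florence (\cite{DF}).

\begin{definition}
Assume that $E$ contains the Galois closure of $K$. A crystalline representation of $G_K$ over $E$ is {\em regular} if, for each embedding $\tau:K\to E$, its $\tau$-labelled Hodge--Tate weights are pairwise distinct.
\end{definition}

Emerton and Gee proved that every $\bar\rho$ has a regular crystalline lift to $\overline{\Z}_p$. We are able to control the coefficients in this statement as well:

\begin{theorem}\label{crys}
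Let $\bar\rho:G_K\to\GL_n(k)$ be a representation.
\begin{enumerate}
\item There is a lift to $\cO$ which is crystalline over a tamely ramified extension of $K$.
\item If $K$ embeds in $E$, there is a crystalline lift to $\cO$.
\item If $E$ contains the Galois closure of $K$, there is a regular crystalline lift to the ring of integers of a finite unramified extension of $E$.
\end{enumerate}
\end{theorem}

For instance, every representation $G_{\Q_p}\to\GL_n(\F_p)$ has a crystalline lift to $\GL_n(\Z_p)$. The proof does not use the results of \cite{EG}. It shares with \cite{GHLS,EG} the device of cancelling obstructions by unramified twists. Note that we give no bound for the weights in Theorem \ref{crys}.

\begin{remark}
Some hypothesis on $E$ is needed in the second item. Crystalline characters $G_K\to\Z_p^\times$ are unramified twists of powers of $\chi$. If $p$ is odd and $K=\Q_p(\mu_p)$, their reductions are unramified, whereas $G_K$ has ramified characters with values in $\F_p^\times$.
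\end{remark}

The proof of Theorem \ref{witt} applies equally to surface groups. It gives a linear counterpart of \cite[Theorem 1.1]{FP}, with no restriction on the genus:

\begin{theorem}\label{surface}
Let $\Sigma_g$ be the closed orientable surface of genus $g\geq 1$. Every homomorphism $\pi_1(\Sigma_g)\to\GL_n(k)$ has a lift to $W(k)$.
\end{theorem}

\section{Lattices and coinvariants}

In this section and the next one $\Gamma$ is either $G_K$ or $\pi_1(\Sigma_g)$. In the first case all actions and cochains are continuous. In the second case we set $\chi=1$.

A {\em lattice} is a free $\cO$-module $M$ of finite rank with a linear action of $\Gamma$. We write $\bar M=M/\varpi M$, $M_E=M\otimes_{\cO}E$ and $M(j)=M\otimes\chi^j$. The module of coinvariants is denoted $M_\Gamma$. For lattices $U$ and $S$, the lattice of all $\cO$-linear maps is $\Hom(U,S)$ and its invariants are $\Hom_\Gamma(U,S)$.

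We use local Tate duality (see \cite[Ch.~VII]{NSW}), or Poincar\'e duality for surfaces, in the following form. The $\cO$-modules $H^i(\Gamma,M)$ are finitely generated, they vanish for $i\geq 3$, and there is a natural isomorphism
\begin{equation}\label{duality}
H^2(\Gamma,M)\cong M(-1)_\Gamma .
\end{equation}
In particular, the dual of $H^2(\Gamma,\Hom(U,S)_E)$ is $\Hom_\Gamma(S,U(1))_E$.

\begin{proposition}\label{torsionfree}
Let $U$ and $S$ be lattices such that the reduction map
\[ \Hom_\Gamma(S,U(1))\to \Hom_\Gamma(\bar S,\bar U(1)) \]
is surjective. Then every extension of $k[\Gamma]$-modules $0\to\bar S\to \bar X\to \bar U\to 0$ is the reduction of an extension of lattices $0\to S\to X\to U\to 0$.
\end{proposition}
\begin{proof}
Set $M=\Hom(U,S)$ and $C=M(-1)_\Gamma$. The trace pairing gives
\[ \Hom_{\cO}(C,\cO)=\Hom_\Gamma(S,U(1)),\qquad \Hom_k(C/\varpi C,k)=\Hom_\Gamma(\bar S,\bar U(1)).\]
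By hypothesis $\dim_k C/\varpi C$ is at most the rank of $C$, so that $C$ is torsion-free. Consider the exact sequence
\[ H^1(\Gamma,M)\to H^1(\Gamma,\bar M)\to H^2(\Gamma,M)\stackrel{\varpi}{\longrightarrow}H^2(\Gamma,M).\]
The last map is injective by (\ref{duality}), and hence the first one is surjective. The first two groups classify the extensions in the statement.
\end{proof}

\section{Lifting socle layers and the proofs of Theorems \ref{witt} and \ref{surface}}

\subsection{Simple modules}
Let $\bar L$ be a simple $k[\Gamma]$-module of finite dimension. Its endomorphism ring is a finite field $k_L$, and $\bar L$ is absolutely simple over $k_L$. Denote by $\cO_L$ the unramified extension of $\cO$ with residue field $k_L$ and by $E_L$ its field of fractions.

\begin{definition}
A {\em good lift} of $\bar L$ is a free $\cO_L$-module $L$, with an $\cO_L$-linear action of $\Gamma$, which lifts the $k_L[\Gamma]$-module $\bar L$.
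\end{definition}

We view a good lift as a lattice over $\cO$. Then $L_E$ is irreducible. Since $\End_\Gamma(L)/\varpi$ injects into $k_L$, we have $\End_\Gamma(L)=\cO_L$. Thus every endomorphism of $\bar L$ lifts to $L$.

\begin{lemma}\label{good}
Every simple module has a good lift. If $\Gamma=G_K$, there is one on which the inertia acts through a finite group of order prime to $p$.
\end{lemma}
\begin{proof}
After replacing $\cO$ by $\cO_L$ we can assume that $\bar L$ is absolutely simple.

Let first $\Gamma=\pi_1(\Sigma_g)$. The obstruction to passing from a lift mod $\varpi^r$ to a lift mod $\varpi^{r+1}$ lies in $H^2(\Gamma,\End(\bar L))$. By duality and Schur's lemma, the trace maps this group isomorphically onto $H^2(\Gamma,k)$. The trace of the obstruction is the obstruction to lifting the determinant. It vanishes because $H_1(\Sigma_g)$ is free abelian.

Let now $\Gamma=G_K$. The wild inertia is a normal pro-$p$ subgroup, so it acts trivially on $\bar L$. The tame quotient is $T\rtimes\widehat{\Z}$, where $T$ is the tame inertia and $\widehat\Z$ is generated by a Frobenius element $\phi$. The image $T_0$ of $T$ in $\GL(\bar L)$ has order prime to $p$. Hence $\bar L$ lifts to a projective $\cO[T_0]$-module $L$. The action of $\phi$ is an isomorphism from $\bar L$ to its twist by the automorphism of $T_0$ induced by $\phi$. By projectivity it lifts to an isomorphism $\Phi$ from $L$ to its twist. As $\GL(L)$ is profinite, sending $\phi$ to $\Phi$ extends the action of $T$ to a continuous action of $T\rtimes\widehat\Z$.
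\end{proof}

\subsection{The socle filtration}\label{socle}
Let $\bar V$ be a nonzero $k[\Gamma]$-module of finite dimension. Recall that its {\em socle} is the sum of its simple submodules. We index the socle filtration decreasingly:
\[ \bar V=\bar F^0\supsetneq \bar F^1\supsetneq\cdots\supsetneq \bar F^{\ell}=0,\]
where $\bar F^{j-1}/\bar F^{j}$ is the socle of $\bar Q_j=\bar V/\bar F^{j}$, for $1\leq j\leq \ell$. Define semisimple modules $\bar S_j$ by
\[ \bar F^j/\bar F^{j+1}=\bar S_j(j),\qquad 0\leq j<\ell .\]
Choose one good lift for each isomorphism class of simple modules occurring in some $\bar S_j$, and let $\cL$ be the finite set of these lifts. Let $S_j$ be the direct sum of members of $\cL$ which lifts $\bar S_j$. Since the same lifts are used for all $j$, and their endomorphisms lift, we have:
\begin{equation}\label{homs}
\Hom_\Gamma(S_j,S_{j-1})\to\Hom_\Gamma(\bar S_j,\bar S_{j-1})\quad\text{is surjective.}
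\end{equation}

\begin{definition}
An {\em adapted lift} of $\bar Q_j$ is a lattice $Q_j$ lifting it, with a filtration by sublattices which lifts the given one and has the graded pieces $S_0,S_1(1),\ldots,S_{j-1}(j-1)$.
\end{definition}

\begin{proposition}\label{adapted}
Let $1\leq j<\ell$. For every adapted lift $Q_j$ of $\bar Q_j$ there is an extension
\[ 0\to S_j(j)\to Q_{j+1}\to Q_j\to 0\]
which is an adapted lift of $\bar Q_{j+1}$. In particular, $\bar V=\bar Q_\ell$ has an adapted lift.
\end{proposition}
\begin{proof}
The module $\bar S_j(j)$ is semisimple. Therefore every homomorphism $\bar S_j(j)\to\bar Q_j(1)$ takes values in the socle of $\bar Q_j(1)$, which is $\bar S_{j-1}(j)$. By (\ref{homs}) it lifts to a homomorphism
\[ S_j(j)\to S_{j-1}(j)\subset Q_j(1).\]
Now apply Proposition \ref{torsionfree} with $S=S_j(j)$, $U=Q_j$ and $\bar X=\bar Q_{j+1}$. The last claim follows by induction, starting from $Q_1=S_0$.
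\end{proof}

\subsection{End of the proofs}
Take $\cO=W(k)$ and let $\bar V$ be the space of $\bar\rho$. Lemma \ref{good} and Proposition \ref{adapted} provide a lift $V$. This proves Theorem \ref{surface} and the first claim of Theorem \ref{witt}.

If $\Gamma=G_K$, choose the members of $\cL$ as in the second part of Lemma \ref{good}. They become unramified over a finite tamely ramified extension $K'$ of $K$. Then $V_E$ has a decreasing filtration by subrepresentations such that the inertia of $K'$ acts on the $j$-th graded piece by $\chi^j$. Representations with this property are called ordinary, and they are semistable by a theorem of Perrin-Riou (\cite{PR}). The Hodge--Tate weights are read off from the graded pieces. \qed

\begin{remark}
Let $G\subseteq\GL_n(k)$ be a subgroup and $\tilde G$ its preimage in $\GL_n(W(k))$, viewed as a discrete group. Classes in $H_2(G)$ are represented by surfaces. Hence Theorem \ref{surface} shows that $H_2(\tilde G)\to H_2(G)$ is surjective, as it is for braid groups by \cite[Lemma 3.2]{FP}.
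\end{remark}

\section{Deforming the graded pieces}

From now on $\Gamma=G_K$. The equality between consecutive Tate twists and the dualizing character was essential above, and the resulting lifts need not be potentially crystalline. We will move them to nearby lifts whose weights are far apart. Denote by $\nu:\Gamma\to\Z_p$ the unramified homomorphism sending Frobenius to $1$.

\subsection{An approximation lemma}
Let $\rho$ be the action of $\Gamma$ on a lattice $V$, filtered by sublattices $F^j$ with free graded pieces $\gr^j$. Let $\fp$ be the algebra of endomorphisms preserving the filtration, $\fn$ the ideal of those sending each $F^j$ into $F^{j+1}$, and $\fl=\fp/\fn=\bigoplus_j\End(\gr^j)$. The group $\Gamma$ acts on all three by conjugation through $\rho$. The projection $\fp\to\fl$ is denoted $\gr$. We fix an $\cO$-linear splitting of the filtration, so that $\gr(x)$ can be viewed as the block diagonal part of $x\in\fp$.

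Let $\fz\subseteq\fl^\Gamma$ be an $\cO$-submodule closed under multiplication. For $Y\in\fz$ the map $\nu Y:\Gamma\to\fl$ is a cocycle. The connecting map of $0\to\fn\to\fp\to\fl\to0$ therefore defines a linear map
\[ \delta:\fz\to H^2(\Gamma,\fn),\qquad \delta(Y)=\partial[\nu Y].\]
For $z\in 1+p\fz$ we have the unramified representation $z^\nu:g\mapsto z^{\nu(g)}$. The following is a version of Hensel's lemma.

\begin{lemma}\label{hensel}
Assume that $p^c$ annihilates the cokernel of $\delta$, and let $m\geq 2c+1$. Let $r:\Gamma\to\fp^\times$ be a continuous map such that:
\begin{enumerate}
\item $r\equiv\rho \pmod{p^{c+1}}$;
\item $r(g)r(h)\equiv r(gh)\pmod{p^m}$ for all $g,h\in\Gamma$;
\item $\gr\, r=\sigma z^\nu$, where $z\in 1+p^{c+1}\fz$ and $\sigma:\Gamma\to\fl^\times$ is a representation commuting with $\fz$.
\end{enumerate}
Then there are $z'\in z+p^{m-c}\fz$ and a representation $\rho':\Gamma\to\fp^\times$ such that $\rho'\equiv r\pmod{p^{m-c}}$ and $\gr\,\rho'=\sigma z'^{\,\nu}$.
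\end{lemma}
\begin{proof}
It is enough to find $r'\equiv r \pmod{p^{m-c}}$ and $z'\in z+p^{m-c}\fz$ which satisfy the hypotheses with $m+1$ in place of $m$. One then iterates and passes to the limit.

Since $\gr\,r$ is a homomorphism, we can write
\[ r(g)r(h)r(gh)^{-1}=1+p^m b(g,h),\qquad b(g,h)\in\fn .\]
By associativity and (1), the reduction of $b$ mod $p^{c+1}$ is a $2$-cocycle with values in $\fn/p^{c+1}$. Its class comes from $H^2(\Gamma,\fn)$, because $H^3(\Gamma,\fn)=0$. Hence there is $Y\in\fz$ such that $\delta(Y)$ reduces to the class of $-p^cb$. This means that there is a continuous map $y:\Gamma\to\fp$ with $\gr\,y=\nu Y$ and
\[ y(g)+\rho(g)y(h)\rho(g)^{-1}-y(gh)\equiv -p^cb(g,h)\pmod{p^{c+1}}.\]
Set $r_1=(1+p^{m-c}y)\,r$. Using (1) and the inequality $2(m-c)\geq m+1$, we find that $r_1$ is multiplicative mod $p^{m+1}$.

Set $z'=(1+p^{m-c}Y)z$. Its two factors commute mod $p^{m+1}$, as $z\equiv1\pmod {p^{c+1}}$. It follows that
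\[ \gr\, r_1=(1+p^{m-c}\nu Y)\,\sigma z^\nu\equiv \sigma z'^{\,\nu}\pmod{p^{m+1}}.\]
We obtain $r'$ by replacing the block diagonal part of $r_1$ with $\sigma z'^{\,\nu}$.
\end{proof}

\subsection{Adapted lifts in general position}
We return to the notation of section \ref{socle} and impose the condition
\begin{equation}\label{separated}
L_E(a)\not\cong L'_E\qquad\text{for all } L,L'\in\cL \text{ and } 0<|a|<\ell .
\end{equation}
This can be achieved by twisting the members of $\cL$ successively by unramified characters with values in $1+\varpi\cO$. Indeed, a comparison of determinants shows that (\ref{separated}) always holds for $L=L'$, and that it excludes only finitely many twists at each step.

Write $S_j=\bigoplus_{L\in\cL}L\otimes_{\cO_L}M_{L,j}$, where the multiplicity spaces $M_{L,j}$ are free $\cO_L$-modules. For an adapted lift we take
\[ \fz=\bigoplus_j\End_\Gamma(S_j)=\bigoplus_{L,j}\End_{\cO_L}(M_{L,j}).\]

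\begin{proposition}\label{generic}
There is an adapted lift of $\bar V$ for which the cokernel of $\delta$ is finite. If moreover $\cO_L=\cO$ for all $L\in\cL$, there is $Y\in\ker\delta$ which acts on each $M_{L,j}$ with pairwise distinct eigenvalues, all lying in $\cO$.
\end{proposition}
\begin{proof}
We first compute $\delta$ for an arbitrary adapted lift. The lattice $\fn$ is filtered, with the graded pieces $\Hom(S_{j-i},S_j)(i)$ for $i\geq1$. By duality and (\ref{separated}) we have
\begin{equation}\label{vanish}
H^2(\Gamma,\Hom(S_{j-i},S_j)_E(i))=0\qquad\text{for } i\geq2 .
\end{equation}
For $i=1$ this group is the space of coinvariants of $\Hom(S_{j-1},S_j)_E$. Set
\[ A_j=\Hom_\Gamma(S_{j-1},S_j)_E=\bigoplus_L\Hom_{\cO_L}(M_{L,j-1},M_{L,j})\otimes_{\cO}E .\]
The trace pairing between $A_j$ and $\Hom_\Gamma(S_j,S_{j-1})_E$ is perfect, so that $A_j$ maps isomorphically onto these coinvariants. As $H^2$ is right exact, we obtain
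\[ H^2(\Gamma,\fn_E)\cong\bigoplus_{j=1}^{\ell-1}H^2(\Gamma,\Hom(S_{j-1},S_j)_E(1))\cong\bigoplus_{j=1}^{\ell-1}A_j .\]

Let $e_j\in H^1(\Gamma,\Hom(S_{j-1},S_j)(1))$ be the class of the extension $F^{j-1}/F^{j+1}$, and set $N_j=\nu\cup e_j\in A_j$. The connecting map $\partial$, followed by the projection onto the pieces with $i=1$, is the cup product with $(e_j)_j$ taken with respect to the commutator bracket. Thus, up to a global sign,
\begin{equation}\label{delta}
\delta(Y)=(Y_jN_j-N_jY_{j-1})_j\in\bigoplus_jA_j .
\end{equation}

For each $L$ the maps $N_j$ define a representation of a linearly oriented quiver of type $A$ over $E_L$, on the spaces $M_{L,j}\otimes_\cO E$. Formula (\ref{delta}) is the differential of the orbit map at this representation. Representations of such a quiver are direct sums of interval modules, which have dimension at most one at each vertex. There are therefore finitely many orbits, each having a point over $E_L$. One of them is open, and there the differential is surjective, since the characteristic is zero. Consequently there is a nonzero polynomial $f$ on $\bigoplus_jA_j$, namely a suitable minor, such that $\delta\otimes E$ is surjective whenever $f(N_1,\ldots,N_{\ell-1})\neq0$.

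We now use the freedom left in Proposition \ref{adapted}. When $Q_j$ is given, the class of $Q_{j+1}$ can be changed by any element of $\varpi H^1(\Gamma,\Hom(Q_j,S_j(j)))$. The element $N_j$ is the image of this class under the composition
\[ H^1(\Gamma,\Hom(Q_j,S_j(j))_E)\to H^1(\Gamma,\Hom(S_{j-1},S_j)_E(1))\stackrel{\nu\,\cup}{\longrightarrow}A_j .\]
The first map is onto, because $H^2(\Gamma,\Hom(Q_{j-1},S_j(j))_E)=0$ by (\ref{vanish}). So is the second: if $\kappa\in H^1(\Gamma,\Z_p(1))$ is the Kummer class of a uniformizer of $K$ and $N\in A_j$, then $\nu\cup N\kappa=\pm N$ by local class field theory.

Hence the attainable values of $N_j$ form a coset of an open subgroup of $A_j$, which is Zariski dense. We choose $Q_2,Q_3,\ldots$ in turn so that $f(N_1,\ldots,N_j,\,\cdot\,)$ never vanishes identically. This proves the first claim.

For the second one, decompose each of the quiver representations into interval modules and let $Y$ act on the summands by pairwise distinct elements of $\cO$. Then (\ref{delta}) vanishes. After multiplying $Y$ by a power of $p$ we have $Y\in\fz$ and $\delta(Y)=0$.
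\end{proof}

\section{Crystalline lifts and proof of Theorem \ref{crys}}

\subsection{Extensions and simple modules}
The next lemma is well known.

\begin{lemma}\label{gaps}
Let $V_E$ be a representation with a decreasing filtration by subrepresentations whose graded pieces are crystalline. Assume that for $i<j$ every Hodge--Tate weight of $\gr^j$ exceeds every weight of $\gr^i$ by at least $2$. Then $V_E$ is crystalline and $H^2(\Gamma,\fn_E)=0$.
\end{lemma}
\begin{proof}
Let $W$ be crystalline with all weights at least $2$. Then $W^*(1)$ has no invariants, so that $H^2(\Gamma,W)=0$. This gives the second claim. By the Euler characteristic formula,
\[\dim H^1(\Gamma,W)=\dim H^0(\Gamma,W)+[K:\Q_p]\dim W.\]
The right-hand side is also the dimension of the subspace $H^1_f(\Gamma,W)$ of crystalline classes, by \cite[Corollary 3.8.4]{BK}. Thus all classes are crystalline. The first claim follows by induction on $j$, with $W=\Hom(V_E/F^j,\gr^j)$.
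\end{proof}

\begin{lemma}\label{cryssimple}
Let $\bar L$ be a simple $k[\Gamma]$-module.
\begin{enumerate}
\item If $K$ embeds in $E$, then $\bar L$ has a crystalline good lift.
\item Assume that $E$ contains the Galois closure of $K$. After a suitable finite unramified extension of $E$, and after any further one, all composition factors of $\bar L$ are absolutely simple and have regular crystalline lifts.
\end{enumerate}
\end{lemma}
\begin{proof}
We can assume that $\bar L$ is absolutely simple, of dimension $d$. From the structure of the tame quotient one knows that $\bar L\otimes\bar k\cong\Ind_{\Gamma'}^\Gamma\bar\theta$, where $\Gamma'=G_{K'}$, the extension $K'/K$ is unramified of degree $d$ and $\bar\theta$ is a character.

Let $\lambda:\Gamma'\to\cO_{K'}^\times$ be the Lubin--Tate character of $K'$ attached to a uniformizer of $K$. It satisfies $\lambda(g\gamma g^{-1})=g(\lambda(\gamma))$ for $g\in\Gamma$. For an embedding $\tau:K'\to\bar E$, the character $\tau\lambda$ is crystalline, with weight $1$ at $\tau$ and weight $0$ at the other embeddings. Fix an embedding $\tau_0$, which in case (1) extends the given embedding of $K$. By local class field theory $\bar\theta$ is the product of the reduction of $(\tau_0\lambda)^a$, for some integer $a$, and an unramified character $\bar\mu$.

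In case (2) enlarge $E$ so that it contains all conjugates of $K'$ and $\bar\mu$ takes values in $k$. This only requires an unramified extension. Let $q'$ be the order of the residue field of $K'$. Choose pairwise distinct integers $a_\tau$, with $a_{\tau_0}\equiv a$ and all others congruent to $0$ modulo $q'-1$. Let $\mu$ be an unramified lift of $\bar\mu$. Then $\Ind_{\Gamma'}^\Gamma\big(\mu\prod_\tau(\tau\lambda)^{a_\tau}\big)$ is a regular crystalline lift.

In case (1) we have to work over $\cO$ itself. As $H^2({\rm Gal}(K'/K),\cO_{K'}^\times)=0$, the inflation-restriction sequence shows that $\lambda$ extends to a cocycle $\Gamma\to\cO_{K'}^\times$, still denoted $\lambda$. Let $A=\cO_{K'}\otimes_{\cO_K}\cO$, with $\Gamma$ acting on the first factor. For $u\in A^\times$ let $c_u:\Gamma\to A^\times$ be the unramified cocycle which sends Frobenius to $u$. Define a lattice $L$ by letting $\Gamma$ act on $A$ by
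\[ g\cdot x=\lambda(g)^a\,c_u(g)\,g(x).\]
Over $\bar E$ it is induced from $(\tau_0\lambda)^a\mu$, where $\mu$ is the unramified character of $\Gamma'$ sending Frobenius to the norm $N_{A/\cO}(u)$. In particular $L$ is crystalline. The same description holds for its reduction, over $\bar k$.

Choose a Frobenius element $\gamma\in\Gamma'$ with $\lambda(\gamma)=1$. It acts on $\bar L\otimes\bar k$ by the scalar $\bar\mu(\gamma)$, which therefore lies in $k$. Since $A/\cO$ is unramified, we can choose $u$ whose norm lifts this scalar. Then $L/\varpi L$ and $\bar L$ are isomorphic over $\bar k$, and hence over $k$.
\end{proof}

\subsection{End of proof of Theorem \ref{crys}}
We choose $\cL$ according to the case at hand.
\begin{itemize}
\item In case (1) we use Lemma \ref{good}. Its lifts are unramified, hence crystalline, over a tamely ramified extension $K'$ of $K$.
\item In case (2) we use Lemma \ref{cryssimple}(1) and set $K'=K$.
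\item In case (3) we first make an unramified extension of $E$, so that Lemma \ref{cryssimple}(2) applies to all composition factors of $\bar V(-j)$, for $0\leq j<n$. We then use its lifts and set $K'=K$.
\end{itemize}
Unramified twists preserve these properties, so we can assume that (\ref{separated}) holds. Let $h$ bound the absolute values of the Hodge--Tate weights of the members of $\cL$.

Let $\rho$ be the adapted lift provided by Proposition \ref{generic}, and let $p^c$ annihilate the cokernel of $\delta$. In case (3) let $Y$ be as in that proposition, and otherwise set $Y=0$. Since $\delta(Y)=0$, there is a cocycle $y:\Gamma\to\fp$ with $\gr\,y=\nu Y$. For an integer $a\geq c+1$ set
\[ w=1+(p-1)p^{2a},\qquad \sigma=\bigoplus_jS_j(jw),\qquad z=1+p^aY .\]
Note that $\chi^w\equiv\chi\pmod{p^{2a}}$ and that $\sigma$ commutes with $\fz$. The map $(1+p^ay)\rho$ is multiplicative mod $p^{2a}$, and its block diagonal part is congruent to $\sigma z^\nu$ mod $p^{2a}$. Let $r$ be obtained by replacing this part with $\sigma z^\nu$. Lemma \ref{hensel}, with $m=2a$, yields a lift $\rho'$ of $\bar\rho$ to $\cO$ such that
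\[ \gr\,\rho'=\sigma z'^{\,\nu},\qquad z'\in 1+p^aY+p^{2a-c}\fz .\]

The $j$-th graded piece of $\rho'$ is $\bigoplus_L L(jw)\otimes_{\cO_L}M_{L,j}$, where $\Gamma$ acts on $M_{L,j}$ by the unramified representation $z'^{\,\nu}$. It is crystalline over $K'$, with weights between $jw-h$ and $jw+h$. If $a$ is so large that $w\geq 2h+2$, then $\rho'$ is crystalline over $K'$ by Lemma \ref{gaps}. This proves (1) and (2).

It remains to make the weights regular in case (3). We have $p^{-a}(z'-1)\equiv Y\pmod{p^{a-c}}$. A monic polynomial close to one with distinct roots in $\cO$ has itself distinct roots in $\cO$. Thus, for large $a$, the element $z'$ is diagonalizable over $E$ on every $M_{L,j}$. It follows that
\[ (\gr\,\rho')_E=W_1\oplus\cdots\oplus W_s,\]
where each $W_t$ lies in a single graded piece and is an unramified twist of some $L_E(jw)$. In particular $W_t$ is regular and crystalline. We number the summands so that $j$ is nondecreasing in $t$, and for $b\geq1$ we set
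\[ \sigma_b=\bigoplus_{t=1}^sW_t\big(t(p-1)p^b\big).\]
As $b\to\infty$ the representations $\sigma_b$ converge uniformly to $\gr\,\rho'$, so that for large $b$ they take values in $\fl^\times$. Also for large $b$, the weights of each summand of $\sigma_b$ exceed those of the preceding summands by at least $2$.

By Lemma \ref{gaps} the group $H^2(\Gamma,\fn)$ associated with $\rho'$ is finite. We can therefore apply Lemma \ref{hensel} to $\rho'$, with $\fz=0$ and with $r$ obtained from $\rho'$ by replacing its block diagonal part with $\sigma_b$, for $b$ large enough. We obtain a lift $\rho''$ of $\bar\rho$ with $\gr\,\rho''=\sigma_b$. It is crystalline by Lemma \ref{gaps}. It is regular because the summands of $\sigma_b$ are regular and have no weight in common. \qed

\begin{remark}
The socle filtration need not be self-dual, and it does not restrict to the socle filtration of a subgroup. For these reasons the argument does not apply as it stands to orthogonal or symplectic representations, or to Galois groups of global fields.
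\end{remark}

\end{document}
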